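\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tw}{\tilde{\omega}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}

\title{\bf Rigidity and nondegeneracy for all simple $C_2$-cofinite vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a simple $C_2$-cofinite vertex operator algebra. We prove that the braided tensor category of grading-restricted generalized $V$-modules is rigid and nondegenerate. Nothing else is assumed: $V$ may have negative weights, its modules need not be completely reducible, and $V'$ need not be isomorphic to $V$. The main step is a structure theorem. After a derivative is added to the conformal vector, $V$ is graded by $\frac12\N$, its weight-zero space is $\C\one$, and its subalgebra of integral weights is self-contragredient and $C_2$-cofinite. This reduces the problem to a recent theorem of McRae. We also determine when the category has a ribbon structure, and we give an example in which it has none.
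\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This paper shows that simplicity and $C_2$-cofiniteness alone make the module category of a vertex operator algebra rigid and nondegenerate.

Huang \cite{H1} proved that the modules for a simple vertex operator algebra $V$ form a modular tensor category under three conditions:
\begin{enumerate}
\item[(i)] $V$ has no negative weights, $V_{(0)}=\C\one$, and $V'\cong V$;
\item[(ii)] all $\N$-gradable weak $V$-modules are completely reducible;
\item[(iii)] $V$ is $C_2$-cofinite.
\end{enumerate}
Without (ii), one works with the category $\Rep(V)$ of grading-restricted generalized modules, whose braided tensor structure comes from \cite{HLZ,H2,H3}. For $V$ simple, $\N$-graded, self-contragredient and $C_2$-cofinite, McRae \cite{M1} showed that rigidity implies nondegeneracy. Rigidity for this class was recently established in \cite{M2}, building on the work of Etingof and Penneys \cite{EP}. That paper also proves rigidity for the category of $C_1$-cofinite modules when it is closed under contragredients and $V$ is simple and self-contragredient.

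All these results on vertex operator algebras assume $V'\cong V$. The reason is that the canonical pairing on $W'\boxtimes W$ takes values in $V'$, whereas an evaluation map must take values in $V$. In general one knows only that $V'$ is a dualizing object \cite{ALSW}. Dong and Mason \cite{DM1} showed that each part of (i) can fail in the presence of (ii) and (iii). Their examples come from shifting the conformal vector of a lattice algebra, and they asked whether every simple rational vertex operator algebra can be shifted to one of CFT type.

We remove (i) entirely, as well as (ii). \emph{For every simple $C_2$-cofinite vertex operator algebra $V$, the category $\Rep(V)$ is a finite, rigid and nondegenerate braided tensor category} (Theorem \ref{main}). The module $V'$ is invertible, and the dual of $W$ is $(V')^{-1}\boxtimes W'$. The statement is sharp in two respects. Rigidity forces $V$ to be a direct sum of simple ideals. Also, the remaining axiom of a modular tensor category, the existence of a ribbon twist, can fail (Theorem \ref{example}).

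The main new ingredient is Theorem \ref{shift}. It says that every simple $C_2$-cofinite $V$ has a conformal vector $\omega+L(-1)h$ for which (i) essentially holds, provided that half-integral weights are allowed. This answers a version of the question of Dong and Mason, with $C_2$-cofiniteness in place of rationality and without their conditions on $h$. We then apply McRae's theorem, which we use and do not reprove, to the subalgebra of integral weights.

For this we need that subalgebra to be $C_2$-cofinite. For algebras of CFT type, $C_2$-cofiniteness of fixed points is due to Miyamoto \cite{Mi2} for finite solvable groups and to Riesen \cite{R} for all finite groups. Since our grading is half-integral, we include a short proof of the case we need. We also note that \cite{Reg} proves, without self-contragredience, that fixed points of finite groups in regular algebras of CFT type are regular. For that class of algebras there may be overlap with our results.

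Section 1 reviews the results we use and proves a finiteness lemma. Section 2 constructs the new conformal vector. Section 3 proves rigidity and nondegeneracy. Section 4 treats duals and twists and gives the example.

\section{Review of module categories and $C_2$-cofiniteness}

A vertex operator algebra $V=\coprod_{n\in\Z}V_{(n)}$ has finite-dimensional weight spaces, which vanish for $n\ll0$. If the weights are allowed to lie in $\frac12\Z$, with no signs in the Jacobi identity, we call $V$ \emph{half-integral}. It is of \emph{CFT type} if it has no negative weights and $V_{(0)}=\C\one$. We write $Y(u,z)=\sum u_nz^{-n-1}$ and $\partial=L(-1)$. For homogeneous $u$, the \emph{degree} of $u_n$ is $\wt u-n-1$. We use three standard facts.
\begin{enumerate}
\item[(F1)] In a weak module, $u_pv_qw$ is a linear combination of the vectors $(u_iv)_{p+q-i}w$. So the vectors $u_nw$ span the submodule generated by $w$ \cite[\S4.5]{LL}.
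\item[(F2)] The kernel of $\partial$ on $V$ lies in $V_{(0)}$. Indeed, if $\partial u=0$, then $Y(u,z)=u_{-1}$ commutes with all vertex operators.
\item[(F3)] $\Hom_V(V,V')\cong(V_{(0)}/L(1)V_{(1)})^*$ for a vertex operator algebra $V$ \cite{L1}.
\end{enumerate}

The objects of $\Rep(V)$ are the weak modules that are direct sums of finite-dimensional generalized $L(0)$-eigenspaces, with the real parts of the eigenvalues bounded below. The \emph{natural} braided tensor structure on $\Rep(V)$ is characterized as follows \cite{HLZ,CKM}. The module $W_1\boxtimes W_2$ is the target of a universal logarithmic intertwining operator $\Y$. The unit is $V$, with unit isomorphisms given by the module actions. The braiding and associativity isomorphisms satisfy
\begin{align}
\cC(\Y(w_1,x)w_2)&=e^{xL(-1)}\Y(w_2,e^{\pi i}x)w_1,\label{braid}\\
\overline{\mathcal A}(\Y(w_1,z_1)\Y(w_2,z_2)w_3)&=\Y(\Y(w_1,z_1-z_2)w_2,z_2)w_3\label{assoc}
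\end{align}
for real $z_1>z_2>z_1-z_2>0$, where the bar denotes extension to the algebraic completion.

Put $\cC^2_{X,Y}=\cC_{Y,X}\cC_{X,Y}$. The \emph{centralizer} of a class of objects consists of all $X$ with $\cC^2_{X,Y}=1$ for every $Y$ in the class. A braided tensor category is \emph{nondegenerate} if the centralizer of the whole category consists of direct sums of copies of the unit. It is \emph{finite} if, as a linear category, it is the category of finite-dimensional modules for a finite-dimensional algebra.

\begin{thm}[{\cite{M1}, \cite[Theorem 1.3]{M2}}]\label{mcrae}
Let $U$ be a simple, $\N$-graded, self-contragredient, $C_2$-cofinite vertex operator algebra. Then $\Rep(U)$, with its natural structure, is a finite nondegenerate ribbon category. In particular it is rigid.
\end{thm}

Let $A$ be a commutative algebra in a braided tensor category. An $A$-module $X$ with action $\rho$ is \emph{local} if $\rho\,\cC^2_{A,X}=\rho$. Local modules form a braided tensor category under $\boxtimes_A$, and $Y\mapsto A\boxtimes Y$ is a tensor functor from the centralizer of $A$ to this category.

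\begin{thm}[{\cite{HKL}, \cite[Theorems 3.13, 3.14]{CKL}, \cite[Theorem 3.65]{CKM}}]\label{ext}
Let $U$ be a $C_2$-cofinite vertex operator algebra of CFT type. Let $A\supset U$ be a half-integral vertex operator algebra with the same conformal vector. Then $A$ is a commutative algebra in $\Rep(U)$, and $\Rep(A)$ is its category of local modules. The resulting braided tensor structure on $\Rep(A)$ is the natural one. The same holds, with the usual signs, for a vertex operator superalgebra $A$ whose even part contains $U$.
\end{thm}

\begin{thm}[{\cite[\S4]{S}}]\label{double}
Let $\cD$ be a finite, rigid, nondegenerate braided tensor category with simple unit. Let $\cE$ be a full subcategory containing the unit and closed under direct sums, subquotients, tensor products and duals. Then the centralizer of the centralizer of $\cE$ is $\cE$.
\end{thm}

Now let $V\neq0$ be half-integral and $C_2$-cofinite. Then $R=V/C_2(V)$ is a finite-dimensional commutative algebra under the product $u_{-1}v$, and each $u_0$ acts on it as a derivation. Let $\Sigma$ be a finite set of homogeneous vectors whose classes, together with that of $\one$, span $R$.

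Li \cite{L2} constructed a filtration $V=E_0\supset E_1=C_2(V)\supset E_2\supset\cdots$ by graded subspaces with the following properties. The product $u_{-1}v$ and the operator $\partial$ make $\gr V=\coprod E_p/E_{p+1}$ a commutative algebra with a derivation of degree one. This algebra is generated by the elements $\partial^k\bar a$ with $a\in\Sigma$ and $k\ge0$. For each $n\geq2$, the space $E_p$ lies in the span of the vectors $u_{-n}v$ when $p$ is large, so the filtration is finite on each weight space. In particular $R\ne0$, and
\begin{equation}\label{span}
V=\operatorname{span}\{a^1_{-n_1}\cdots a^r_{-n_r}\one\mid r\geq 0,\ a^i\in\Sigma,\ n_i\ge1\}.
\end{equation}

A derivation of a commutative $\C$-algebra kills idempotents and preserves the nilradical, and $R$ is spanned by idempotents and nilpotents. Hence derivations of $R$ take values in its nilradical, and $\partial^k\bar a\in\gr V$ is nilpotent for $k\ge1$.

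The next lemma is known for $\N$-graded algebras \cite{ABD,Mi1}. We need it with negative weights allowed.

\begin{lemma}\label{finite}
Every finitely generated weak $V$-module lies in $\Rep(V)$. In particular, $L(0)$ is locally finite on every weak $V$-module.
\end{lemma}

\begin{proof}
Let $w$ be a vector in a weak module. Choose $l\ge0$ with $a_nw=0$ for $a\in\Sigma$ and $n\ge l$. Choose $s\ge2$ with $\wt a+s-l-1>0$ for $a\in\Sigma$.

The quotient of $\gr V$ by the ideal generated by the $\partial^k\bar a$ with $k\ge s-1$ is generated by finitely many algebraic elements, so it is finite-dimensional. Hence there is $n_0$ such that every homogeneous $u$ with $\wt u>n_0$ is a sum of vectors $a_{-n}b$ of the same weight, with $a\in\Sigma$, $n\ge s$ and $b$ homogeneous. For such a vector, the Jacobi identity gives
\begin{equation}\label{recursion}
\begin{split}
(a_{-n}b)_mw={}&-\sum_{i=1}^l\binom li(a_{i-n}b)_{m-i}w\\
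&+\sum_{j\ge0}(-1)^j\binom{-n}{j}a_{l-n-j}b_{m-l+j}w.
\end{split}
\end{equation}
Here $b$ and the $a_{i-n}b$ have smaller weight than $a_{-n}b$, and each $a_{l-n-j}$ has positive degree.

For $d\in\frac12\Z$, let $W(d)$ be the span of the $u_mw$ with $u_m$ of degree $d$. Let $W^0(d)$ be the span of those with $\wt u\le n_0$. The spaces $W^0(d)$ are finite-dimensional and vanish for $d$ less than some $d_0$. By (\ref{recursion}) and induction on $\wt u$, we have $W(d)=0$ for $d<d_0$, and
\[
W(d)\subset W^0(d)+\sum_{a\in\Sigma}\ \sum_{d_0\le d'<d}a[d-d']\,W(d').
\]
Here $a[e]$ is the mode of $a$ of degree $e$, or zero if there is none. By induction on $d$, every $W(d)$ is finite-dimensional.

By (F1), $L(0)$ preserves $W(0)$, which contains $w$. So $w$ is a sum of generalized eigenvectors. If $w$ is itself a generalized eigenvector, the $W(d)$ are the generalized eigenspaces of the submodule it generates. The lemma follows.
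\end{proof}

\section{Changing the conformal vector}

In this section $V$ is a simple $C_2$-cofinite vertex operator algebra. Choose a unital algebra homomorphism $R\to\C$, and let $\ep:V\to\C$ be the resulting functional. Homogeneous elements of $R$ of nonzero weight are nilpotent, so $\ep$ vanishes on $V_{(n)}$ for $n\ne0$. Since $u_0$ maps $R$ into its nilradical, we have, for all $u\in V$,
\begin{equation}\label{eps}
\ep(\one)=1,\qquad \ep u_{-1}=\ep(u)\ep,\qquad \ep u_n=0\quad(n=0\text{ or }n\le-2).
\end{equation}
In particular $\ep\partial=\ep\omega_0=0$.

The series $\ep(Y(u,z)v)$ is a Laurent polynomial. Let $B(u,v)$ be its value at $z=1$. If $a\in V$ and $k\ge0$ satisfy $\ep a_k=0$, the commutator formula gives
\begin{equation}\label{ward}
\sum_{j=0}^k\binom kjB(a_ju,v)+B(u,a_kv)=0.
\end{equation}

\begin{lemma}\label{nondeg}
If $B(u,V)=0$, then $u=0$.
\end{lemma}

\begin{proof}
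Since $\ep\partial=0$, we have $\ep(Y(u,z)\partial v)=-\frac{d}{dz}\ep(Y(u,z)v)$. So all derivatives of $\ep(Y(u,z)v)$ vanish at $z=1$, and this Laurent polynomial is zero. By skew-symmetry, $\ep(Y(v,z)u)=0$ for all $v$. By (F1), $\ep$ vanishes on the ideal generated by $u$. As $V$ is simple and $\ep\ne0$, we get $u=0$.
\end{proof}

The next proposition removes the obstruction to making $\ep$ invariant under $L(1)$ by a shift of $\omega$. Its last step is related to the integrability theorem of \cite{DM2}.

\begin{prop}\label{key}
If $a\in V_{(1)}$ and $\ep a_1=0$, then $\ep(L(1)a)=0$.
\end{prop}

\begin{proof}
We first show that $a_0$ is nilpotent on each weight space. By (\ref{ward}),
\[
B((a_0+a_1)u,v)=-B(u,a_1v).
\]
The operator $a_1$ lowers weights, so it is locally nilpotent. If $(a_0+a_1)u=\lambda u$, it follows that $\lambda^kB(u,v)=0$ for each $v$ and large $k$. By Lemma \ref{nondeg}, $a_0+a_1$ has no nonzero eigenvalue. On the finite-dimensional space $V_{\le n}=\coprod_{m\le n}V_{(m)}$ it is block triangular with diagonal part $a_0$. This proves the claim.

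Put $\chi=\ep(L(1)a)$, and define operators of degrees $1$ and $0$ by the finite sums
\[
x=\sum_{j\ge0}\frac1{j!}(L(1)^ja)_{-1-j},\qquad
y=\sum_{j\ge0}\frac1{j!}(L(1)^ja)_{-j}.
\]
The operators $-x$, $-y$ and $L(1)$ are the transposes of $a_1$, $a_0$ and $L(-1)$ acting on the contragredient module $V'$. The relations $[L(-1),a_1]=-a_0$ and $[L(-1),a_0]=0$ on $V'$ therefore give
\[
[L(1),x]=y,\qquad [L(1),y]=0.
\]
By (\ref{eps}), $\ep x=0$ and $\ep y=\chi\ep$. Thus $\ep L(1)^kx=k\chi\,\ep L(1)^{k-1}$, and
\begin{equation}\label{factorial}
\ep(L(1)^kx^k\one)=k!\,\chi^k.
\end{equation}
It remains to show that $x^k\one=0$ for some $k$.

By the commutator formula, $[x,Y(u,z)]=Y(A(z)u,z)$, where
\[
A(z)=\sum_{i,j\ge0}\frac1{j!}\binom{-1-j}{i}z^{-1-i-j}(L(1)^ja)_i.
\]
The term $i=j=0$ is $z^{-1}a_0$, and all other terms lower weights. Hence $A(z)$ is nilpotent on $V_{\le n}[z^{-1}]$ for each $n$. Now
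\[
Y(u,z)x^k\one=\sum_{i\ge0}(-1)^i\binom ki x^{k-i}e^{z\partial}A(z)^iu.
\]
For fixed $u$, only finitely many $A(z)^iu$ are nonzero. So the order of the pole of this series at $z=0$ is bounded independently of $k$.

Consider the sequences $\xi\in\prod_{k\ge0}V$ such that, for each $u\in V$, one has $u_n\xi=0$ for large $n$. By the commutator formula they form a subspace stable under all modes, and hence a weak $V$-module. We have just shown that it contains $\xi=(x^k\one)_{k\ge0}$. By Lemma \ref{finite}, $p(L(0))\xi=0$ for some nonzero polynomial $p$. Since $x^k\one\in V_{(k)}$, we get $x^k\one=0$ for large $k$. By (\ref{factorial}), $\chi=0$.
\end{proof}

\begin{thm}\label{shift}
Let $V$ be a simple $C_2$-cofinite vertex operator algebra. There is $h\in V_{(1)}$ such that $V$, with the conformal vector $\tw=\omega+L(-1)h$, is a half-integral vertex operator algebra of CFT type whose weight-one space is annihilated by $\tilde L(1)=\tw_2$.
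\end{thm}

\begin{proof}
\emph{Step 1: construction of $\tw$.}
The form $\ep(a_1b)$ on $V_{(1)}$ is symmetric, by skew-symmetry and $\ep\partial=0$. By Proposition \ref{key}, $\ep L(1)$ vanishes on its radical. So there is $g\in V_{(1)}$ with $\ep L(1)=2\ep g_1$ on $V_{(1)}$. Both sides vanish on the other weight spaces. The vector $\nu=\omega+\partial g\in V_{(2)}$ then satisfies
\[
\nu_0=\partial,\qquad \nu_1=H:=L(0)-g_0,\qquad \ep\nu_2=0.
\]

The operator $H$ preserves each $V_{(n)}$. It satisfies $H\one=0$, $\ep H=0$ and
\[
H(u_nv)=(Hu)_nv+u_nHv-(n+1)u_nv.
\]
Its generalized eigenspaces $V^\lambda$, $\lambda\in\C$, thus form a second grading compatible with the first. We have $u_nV^\mu\subset V^{\lambda+\mu-n-1}$ for $u\in V^\lambda$, and $\ep(V^\lambda)=0$ for $\lambda\ne0$. Let $\tw\in V_{(2)}$ be the component of $\nu$ in $V^2$, and put $D=\tw_2$. Taking homogeneous parts for the second grading gives
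\[
\tw_0=\partial,\qquad\tw_1=H,\qquad\ep D=0.
\]
The operator $D$ lowers both gradings by one.

\emph{Step 2: the eigenvalues of $H$.}
Let $I=\ker\ep$ and $I^\lambda=I\cap V^\lambda$, and let $N$ be the locally nilpotent part of $H$. Then $V=\C\one\oplus I$, and $I$ is bigraded and stable under $\partial$, $D$ and $N$. For $u\in I$ we have $B(u,\one)=0$. So by Lemma \ref{nondeg}, $B(u,I)\ne0$ for nonzero $u\in I$.

Let $u\in I^\lambda$ and $v\in I^\mu$. The number $\ep(u_nv)$ vanishes unless $n+1=\lambda+\mu$, and by (\ref{eps}) it vanishes for $n\le0$. Hence $\ep(Y(u,z)v)=B(u,v)z^{-\lambda-\mu}$, and
\begin{equation}\label{sum}
B(u,v)\ne0\quad\Longrightarrow\quad\lambda+\mu\in\{2,3,4,\dots\}.
\end{equation}
It also follows that $B(u,\partial v)=-B(\partial u,v)=(\lambda+\mu)B(u,v)$. So (\ref{ward}), with $a=\tw$ and $k=2$, becomes
\begin{equation}\label{mobius}
B((\lambda-\mu+2N)u,v)+B(Du,v)+B(u,Dv)=0.
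\end{equation}

Suppose $I^\lambda\ne0$. Among the nonzero spaces $V_{(n)}\cap I^{\lambda-k}$ with $k\in\N$, choose one with $n$ minimal. It is killed by $D$ and stable under $N$, so it contains $u\ne0$ with $Du=Nu=0$. Choose $v\in V_{(m)}\cap I^\mu$ with $B(u,v)\ne0$ and $m$ minimal. Then $B(u,Dv)=0$, and (\ref{mobius}) gives $\lambda-k=\mu$. By (\ref{sum}), $2(\lambda-k)\in\{2,3,\dots\}$. We conclude that
\[
V=\C\one\oplus V^1\oplus V^{3/2}\oplus V^2\oplus\cdots.
\]
We may take $\Sigma$ to consist of bihomogeneous vectors in $I$. Then (\ref{span}) shows that each $V^\lambda$ is finite-dimensional.

\emph{Step 3: the Virasoro relations.}
By Step 2, $\tw_n\tw=0$ for $n\ge4$, and $\tw_3\tw\in\C\one$. Skew-symmetry then gives first $\tw_2\tw=0$ and next $2\tw_0\tw=\partial(\tw_1\tw)$. Thus $\partial(H\tw-2\tw)=0$, and $H\tw=2\tw$ by (F2). By the commutator formula, the operators $\tilde L(n)=\tw_{n+1}$ satisfy the Virasoro relations. In particular $[D,\partial]=2H$, and $N$ commutes with $\partial$ and $D$.

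\emph{Step 4: $H$ is semisimple.}
On $I^\mu$ we have $D\partial=\partial D+2H$, and the two summands commute. The nonzero eigenvalues of $\partial D$ on $I^\mu$ are eigenvalues of $D\partial$ on $I^{\mu-1}$. By induction on $\mu$, all eigenvalues of $D\partial$ on $I^\mu$ are positive. Hence $I^\lambda=Q^\lambda+\partial I^{\lambda-1}$, where $Q^\lambda=I^\lambda\cap\ker D$. So $I$ is the sum of the spaces $\partial^kQ^\mu$.

By (\ref{mobius}), $B((\lambda-\mu+2N)Q^\lambda,Q^\mu)=0$. If $\lambda\ne\mu$, the operator $\lambda-\mu+2N$ is invertible on $Q^\lambda$. So in all cases $B(NQ^\lambda,Q^\mu)=0$. It follows that $B(NQ^\lambda,\partial^kQ^\mu)=0$ for all $k$ and $\mu$, whence $NQ^\lambda=0$. Since $N$ commutes with $\partial$, we get $N=0$.

Thus $(V,\tw)$ is a half-integral vertex operator algebra of CFT type, and $DV^1\subset I^0=0$.

\emph{Step 5: $\tw-\omega$ is a derivative.}
The vector $u=\tw-\omega\in V_{(2)}$ satisfies $u_0=0$ on $V$. By skew-symmetry,
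\[
0=u_0\omega=\partial(u-\partial h),\qquad
h=\sum_{i\ge2}\frac{(-1)^i}{i!}\partial^{i-2}L(i-1)u\in V_{(1)}.
\]
By (F2), $u=\partial h$.
\end{proof}

\section{The proof of rigidity and nondegeneracy}

Let $V$ and $\tw$ be as in Theorem \ref{shift}. Write $A$ for the half-integral vertex operator algebra $(V,\tw)$. In the next two propositions, weights refer to $\tw$. Write $A=U\oplus J$, where $U$ has weights in $\Z$ and $J$ has weights in $\frac12+\Z$.

\begin{prop}\label{even}
The vertex operator algebra $U$ is simple, of CFT type, self-contragredient and $C_2$-cofinite.
\end{prop}

\begin{proof}
Since $A$ is simple, (F1) shows that $U$ is simple and that $J$ is zero or an irreducible $U$-module. By Theorem \ref{shift} and (F3), $U$ is of CFT type and self-contragredient. To prove $C_2$-cofiniteness we may assume $J\ne0$. Take $\Sigma$ to consist of vectors of positive weight. We call the following vectors of $U$ \emph{elementary}:
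\[
a_{-1-k}\one\quad(a\in\Sigma\cap U),\qquad
a_{-1-j}b_{-1-k}\one\quad(a,b\in\Sigma\cap J),\qquad j,k\ge0.
\]

We claim that there is an integer $s\geq1$ such that all elementary vectors of weight greater than $s$ lie in $C_2(U)$. This is clear for the first kind. For the second kind, fix $a^1,a^2\in\Sigma\cap J$. By simplicity, (F1) and $A_{(0)}=\C\one$, there are homogeneous $a^3,a^4\in J$ and $q\in\Z$ with $a^3_qa^4=\one$. Choose $t\in\N$ with $(z_i-z_j)^t[Y(a^i,z_i),Y(a^j,z_j)]=0$ for all $i\ne j$. Let $\varphi$ be a functional on $U$ that is supported in weight $n$ and vanishes on $C_2(U)$. Put
\[
f=\varphi(Y(a^1,z_1)\cdots Y(a^4,z_4)\one),\qquad P=f\prod_{i<j}(z_i-z_j)^t.
\]
The vertex operators in $P$ may be permuted, so $P$ contains no negative powers. It is therefore a homogeneous polynomial of degree $n+6t-\sum_i\wt a^i$.

For $\{i,j,k,l\}=\{1,2,3,4\}$, associativity gives
\begin{multline*}
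P|_{z_i=z_j+x}=\pm\, x^t(z_k-z_l)^t\prod_{r\in\{k,l\}}(z_j+x-z_r)^t(z_j-z_r)^t\\
\cdot\varphi\bigl(Y(Y(a^i,x)a^j,z_j)\,Y(a^k,z_k)Y(a^l,z_l)\one\bigr).
\end{multline*}
The coefficients of $Y(a^i,x)a^j$ and of $Y(a^k,z_k)Y(a^l,z_l)\one$ lie in $U$. Since $\varphi$ kills $C_2(U)$, the last factor contains no positive power of $z_j$. So the left side has degree at most $4t$ in $z_j$, that is,
\[
(\partial_{z_i}+\partial_{z_j})^{4t+1}P=0\qquad(i\ne j).
\]
Four of the six operators $\partial_{z_i}+\partial_{z_j}$ form a basis of the span of $\partial_{z_1},\dots,\partial_{z_4}$. Hence $P=0$ or $\deg P\le16t$.

Thus $P=0$ when $n>10t+\sum_i\wt a^i$. As $f$ lies in the field $\C((z_1))\cdots((z_4))$, it follows that $f=0$. The coefficient of $z_3^{-q-1}z_4^0$ gives $\varphi(Y(a^1,z_1)Y(a^2,z_2)\one)=0$. Since $\varphi$ was arbitrary and $\Sigma$ is finite, the claim follows.

All the generators $\partial^k\bar a$ of $\gr A$ are now nilpotent, including those with $k=0$. So there is a constant $c$ such that a nonzero monomial in them has at most $c$ factors with $k<2s$. A nonzero monomial of weight $n$ therefore has at most $c+n/(2s)$ factors. If $n\in\Z$, an even number of these factors come from $J$, and we group those in pairs. Lifting the monomials to $A$, we see that $U_{(n)}$ is spanned by vectors
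\[
u^1_{-1}\cdots u^r_{-1}\one,\qquad u^i\text{ elementary},\quad \sum_i\wt u^i=n,\quad r\le c+\frac n{2s}.
\]
If $n>2sc$, then $n>sr$, so some $u^i$ has weight greater than $s$ and lies in $C_2(U)$. The product then vanishes in the algebra $U/C_2(U)$. Hence $U_{(n)}\subset C_2(U)$ for $n>2sc$.
\end{proof}

The next step uses the standard theory of simple current extensions; compare \cite{CKL,CKM}.

\begin{prop}\label{half}
The category $\Rep(A)$, with its natural structure, is a finite, rigid and nondegenerate braided tensor category.
\end{prop}

\begin{proof}
By Proposition \ref{even} and Theorem \ref{mcrae}, $\cD=\Rep(U)$ has these properties. So we may assume $J\ne0$. By Theorem \ref{ext}, $\Rep(A)$ is the category of local $A$-modules in $\cD$. We suppress associativity and unit isomorphisms.

The multiplication $\mu:J\boxtimes J\to U$ is nonzero, hence surjective. Associativity gives $\mu\boxtimes1_J=1_J\boxtimes\mu$, and so $\mu\boxtimes1_{J\boxtimes J}=1_{J\boxtimes J}\boxtimes\mu$. On $(\ker\mu)\boxtimes J\boxtimes J$ the left side vanishes, while the right side has image $\ker\mu$. Hence $\mu$ is an isomorphism and $J$ is invertible.

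Let $\cE$ consist of the finite direct sums of copies of $U$ and $J$, and let $\cD_0$ be its centralizer. This is a finite rigid tensor subcategory of $\cD$. For an $A$-module $X$ in $\cD$, the action $\rho:J\boxtimes X\to X$ is an isomorphism, because $\rho(1_J\boxtimes\rho)=\mu\boxtimes1_X$. So $X$ is local if and only if $X\in\cD_0$. Thus $\Rep(A)$ is the category of all $A$-modules in $\cD_0$, and it is finite.

The tensor functor $F=A\boxtimes-:\cD_0\to\Rep(A)$ takes objects with duals to objects with duals. For $X\in\Rep(A)$, the action $F(X)\to X$ has the $A$-linear section
\[
\tfrac12(1_X,\rho^{-1}):X\to X\oplus(J\boxtimes X)=F(X).
\]
So $X$ is a direct summand of $F(X)$, and it has duals. This proves rigidity.

Suppose that $X$ centralizes all of $\Rep(A)$, and let $Y\in\cD_0$. The composition
\[
X\boxtimes Y\to X\boxtimes F(Y)\to X\boxtimes_AF(Y)
\]
is an isomorphism. Both arrows commute with the double braidings: the first by naturality, and the second by the definition of the braiding of local modules. Hence $X$ centralizes $\cD_0$ in $\cD$, and $X\in\cE$ by Theorem \ref{double}. Since $F(U)\cong F(J)\cong A$, the module $F(X)$ is a direct sum of copies of the simple module $A$. So is its summand $X$. This proves nondegeneracy.
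\end{proof}

We now return to the original conformal vector.

\begin{thm}\label{main}
Let $V$ be a simple $C_2$-cofinite vertex operator algebra. Then $\Rep(V)$, with its natural structure, is a finite, rigid and nondegenerate braided tensor category. If $V$ also satisfies {\rm(ii)}, then $\Rep(V)$ is a nondegenerate braided fusion category.
\end{thm}

\begin{proof}
The algebras $V$ and $A$ have the same weak modules. Objects of $\Rep(A)$ have finite length, so they lie in $\Rep(V)$ by Lemma \ref{finite}.

Conversely, let $W\in\Rep(V)$. Its finitely generated submodules lie in $\Rep(A)$, by Lemma \ref{finite} applied to $A$. For each of the finitely many simple objects of $\Rep(A)$, choose an eigenvalue $\lambda_i$ of $L(0)$ on it. The length of a finitely generated submodule of $W$ is then at most $\sum_i\dim W_{[\lambda_i]}$, where $W_{[\lambda]}$ is the generalized $L(0)$-eigenspace. So $W$ has finite length, and $W\in\Rep(A)$. Thus $\Rep(V)=\Rep(A)$.

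On every module, $\tilde L(-1)=L(-1)$ and $\tilde L(0)=L(0)-h_0$. The conformal vector enters the definition of a logarithmic intertwining operator only through $L(-1)$. So $V$ and $A$ have the same intertwining operators and the same tensor products.

The operators $L(0)$ and $\tilde L(0)$ commute, and both have finite-dimensional generalized eigenspaces. They therefore define the same graded dual space and the same algebraic completion. For bihomogeneous $w_1$ and $w_2$, the homogeneous components of $\Y(w_1,z)w_2$ are the same for both gradings, since they are indexed by the powers of $z$. Hence (\ref{braid}) and (\ref{assoc}) are the same conditions for $V$ and for $A$, and the natural structure on $\Rep(A)$ is the natural structure on $\Rep(V)$.

The first assertion now follows from Proposition \ref{half}. Objects of $\Rep(V)$ are $\N$-gradable, so under (ii) the category is semisimple.
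\end{proof}

\begin{rema}
The unit object of a finite rigid tensor category is semisimple \cite[Theorem 4.3.8]{EGNO}. So the conclusion of Theorem \ref{main} can hold only if $V$ is a direct sum of simple ideals.
\end{rema}

\section{Duals, balancing axioms and ribbon structures}

Let $V$ be simple and $C_2$-cofinite. A \emph{twist} is a natural automorphism $\vartheta$ of the identity functor with
\[
\vartheta_{X\boxtimes Y}=\cC^2_{X,Y}(\vartheta_X\boxtimes\vartheta_Y).
\]
It is a \emph{ribbon twist} if also $\vartheta_{W^*}=(\vartheta_W)^*$ for all $W$. As in \cite[\S4]{H1}, $\theta=e^{2\pi iL(0)}$ is a twist. By Theorem \ref{main}, any ribbon twist makes $\Rep(V)$ a modular tensor category, not necessarily semisimple.

\begin{thm}\label{twist}
The module $V'$ is invertible, and $W'\cong V'\boxtimes W^*$ naturally in $W$. Define a monoidal automorphism $m$ of the identity functor by $\cC^2_{V',W}=1_{V'}\boxtimes m_W$. Then the ribbon twists on $\Rep(V)$ are exactly the $\theta\gamma$, where $\gamma$ is a monoidal automorphism of the identity functor with $\gamma^2=m$. In particular, $\theta$ is a ribbon twist if and only if $V'\cong V$.
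\end{thm}

\begin{proof}
The symmetries of intertwining operators give a natural isomorphism $\Hom(X\boxtimes W,V')\cong\Hom(X,W')$; see \cite{HLZ,ALSW}. By rigidity, the left side is $\Hom(X,V'\boxtimes W^*)$. So $W'\cong V'\boxtimes W^*$ naturally. Taking $W=V'$ shows that $V'$ is invertible. Hence $m$ is well defined, and it is monoidal by the hexagon axioms.

The transpose of $\theta_W$ is $\theta_{W'}$. By naturality, $1_{V'}\boxtimes(\theta_W)^*=\theta_{V'\boxtimes W^*}$. Since $\theta_{V'}=1$, this says that
\[
(\theta_W)^*=m_{W^*}\theta_{W^*}.
\]
The twists are the $\theta\gamma$ with $\gamma$ monoidal, and such a $\gamma$ satisfies $(\gamma_W)^*=\gamma_{W^*}^{-1}$. So $\theta\gamma$ is a ribbon twist exactly when $\gamma^2=m$. Finally, by nondegeneracy, $m=1$ exactly when $V'\cong V$.
\end{proof}

If $V'$ is the square of an invertible object, the double braiding with that object gives a square root of $m$. In general there is none. The following example is modeled on the Drinfeld double of Sweedler's Hopf algebra, which has no ribbon element \cite{KR}.

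Let $S$ be the tensor product of the symplectic fermion superalgebra and the $bc$-system. It is generated by odd vectors $\psi^+,\psi^-,b,c$, whose nonzero anticommutators are
\[
[\psi^+_p,\psi^-_q]=p\,\delta_{p+q,0},\qquad[b_p,c_q]=\delta_{p+q,-1}.
\]
It is the irreducible Fock module on a vacuum killed by all modes of these four vectors with nonnegative index. We give it the conformal vector $\psi^-_{-1}\psi^+_{-1}\one+c_{-2}b_{-1}\one$. Then $\psi^\pm$ and $b$ have weight $1$, and $c$ has weight $0$.

\begin{thm}\label{example}
The even part $V$ of $S$ is a simple $C_2$-cofinite vertex operator algebra of CFT type, and $\Rep(V)$ has no ribbon twist.
\end{thm}

\begin{proof}
Let $K$ be the odd part of $S$. Since $S$ is simple, $V$ is simple and $K$ is an irreducible $V$-module. Since $S_{(0)}=\C\one\oplus\C c$, the algebra $V$ is of CFT type. The even part of the symplectic fermions is $C_2$-cofinite \cite{A}, and that of the $bc$-system is a lattice vertex algebra. The algebra $V$ is a sum of two irreducible modules for their tensor product, so it is $C_2$-cofinite by \cite{ABD}.

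A nonzero $S$-module with weights bounded below contains a copy of $S$, up to parity. Indeed, $\psi^+_0$, $\psi^-_0$ and $b_0$ anticommute and have square zero. So they have a common null vector of definite parity in a lowest weight space, and this vector generates a Fock module.

Applying this to $S'=V'\oplus K'$ gives $V'\cong V$ or $V'\cong K$. Since $L(1)b_{-1}c=b_0c=\one$, (F3) excludes the first case. Thus $K\cong V'$ is invertible, and the multiplication of $S$ gives $K\boxtimes K\cong V$. Hence $m^2=1$, while $m\ne1$ by nondegeneracy. So there is a simple module $W$ with $m_W=-1$.

Suppose that $\gamma$ is monoidal and $\gamma^2=m$. Then $\gamma_W=\pm i$. By rigidity $W\boxtimes W\ne0$, and any simple submodule $X$ of it has $m_X=1$ and $\gamma_X=-1$. Since $m_X=1$, Theorem \ref{ext} makes $X\oplus(K\boxtimes X)$ an $S$-module. It contains $S$, so $X\cong V$ or $X\cong K$. As $\gamma_V=1$, we conclude that $\gamma_K=-1$. The eigenspaces of $\gamma$ then split every extension of $V$ by $K$. We obtain a contradiction by constructing one that does not split.

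Consider the Fock module freely generated by an even vector $v$ killed by $\psi^+_n$ for $n\ge1$ and by $\psi^-_n,b_n,c_n$ for $n\ge0$. It is an $S$-module. The odd vector $\psi^+_0v$ generates a copy of $S$ with reversed parity, and the quotient is $S$. The even part $E$ therefore fits into an exact sequence
\[
0\to K\to E\to V\to0.
\]
The weight-zero space of $E$ has basis $v$, $c_{-1}\psi^+_0v$. The operator $L(-1)$ sends these to the linearly independent vectors $\psi^-_{-1}\psi^+_0v$ and $c_{-2}\psi^+_0v$. A module map $V\to E$ sends $\one$ to a weight-zero vector killed by $L(-1)$, so it is zero. Hence the sequence does not split.

Thus $m$ has no monoidal square root, and Theorem \ref{twist} completes the proof.
\end{proof}

\begin{rema}
The example shows that half-integral weights cannot be avoided in Theorem \ref{shift}: if $J=0$, then Theorem \ref{mcrae} supplies a ribbon twist. The example is not semisimple. We do not decide whether a ribbon twist always exists under (ii) and (iii), nor whether (ii) implies (iii).
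\end{rema}

\end{document}
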